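\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{addendum}[theorem]{Addendum}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\newcommand{\Fu}{\mathcal F^u}
\newcommand{\Fs}{\mathcal F^s}
\newcommand{\oU}{\overline U}
\newcommand{\uU}{\underline U}
\newcommand{\oS}{\overline S}
\newcommand{\uS}{\underline S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[At most two measures of maximal entropy]{At most two ergodic measures of maximal entropy for non-wandering accessible partially hyperbolic diffeomorphisms with one-dimensional center}
\author{Claude}
\date{Autonomous unpublished manuscript}

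\begin{abstract}
We prove that a $C^1$ partially hyperbolic diffeomorphism with one-dimensional center, on a closed manifold of any dimension, has at most two ergodic measures of maximal entropy if it is accessible and has no wandering points. When there are two, they are hyperbolic and their center exponents have opposite signs. We assume neither dynamical coherence, nor compactness of center leaves, nor minimality of the strong foliations. The result applies to every accessible volume preserving system with one-dimensional center, and to every non-wandering partially hyperbolic diffeomorphism of a $3$-manifold whose fundamental group is not virtually solvable.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a diffeomorphism of a closed connected manifold $M$. An invariant probability has maximal entropy when its entropy equals $h:=h_{top}(f)$. We write m.m.e.\ for an \textbf{ergodic} probability with this property. A transitive Anosov diffeomorphism has exactly one m.m.e. We ask what remains of this fact when a one-dimensional center direction is added.

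\begin{definition}
A $C^1$ diffeomorphism is \textbf{partially hyperbolic} if it has a dominated splitting $TM=E^s\oplus E^c\oplus E^u$ into non-zero bundles, with $E^s$ uniformly contracted and $E^u$ uniformly expanded. In this paper $\dim E^c=1$.
\end{definition}

The bundles $E^s$ and $E^u$ are tangent to invariant foliations $\Fs$ and $\Fu$. A union of leaves of $\Fs$ (resp.\ $\Fu$) is \emph{$s$-saturated} (resp.\ \emph{$u$-saturated}), and a set with both properties is \emph{$su$-saturated}. The map is \emph{accessible} if $M$ is the only non-empty $su$-saturated set, and \emph{non-wandering} if its non-wandering set is $M$. The center exponent of an ergodic measure is $\lambda_c(\mu)=\int\log\|Df|E^c\|\,d\mu$, and $\mu$ is \emph{hyperbolic} if $\lambda_c(\mu)\ne0$.

With one-dimensional center an m.m.e.\ always exists \cite{DFPV,LVY}. The difficulty is to count them. For compact center leaves the basic result is the following.

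\begin{theorem}[\cite{RHRHTU}]
Let $f$ be an accessible, dynamically coherent, $C^{1+\alpha}$ partially hyperbolic diffeomorphism of a $3$-manifold with compact center leaves. Either $f$ has a single m.m.e., of zero center exponent, or it has finitely many, all hyperbolic, and both signs occur.
\end{theorem}

On nilmanifolds other than $\mathbb T^3$, Ures, Viana and Yang \cite{UVY} showed that the finite number is two. On $\mathbb T^3$, Rocha and Tahzibi \cite{RT} proved that a periodic center leaf with Morse--Smale dynamics, having one sink and one source, forces either exactly two m.m.e.'s or an invariant $su$-torus. They also gave a transitive example with three. In that setting they asked whether an accessible map can have two m.m.e.'s of positive exponent, and whether hyperbolic and non-hyperbolic m.m.e.'s can coexist. Crisostomo and Cubas \cite{CC} study the non-hyperbolic m.m.e.'s of transitive systems of this class.

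For non-compact center leaves the main known result concerns maps that move each point a bounded distance along its center leaf.

\begin{theorem}[\cite{BFT,CP}]
Let $f$ be an accessible $C^2$ discretized Anosov flow whose two strong foliations are minimal. Either $f$ has a single m.m.e., of zero center exponent, or it has exactly two, with exponents of opposite signs.
\end{theorem}

Uniqueness is also known for maps of $\mathbb T^3$ homotopic to Anosov \cite{U}, and finiteness holds when the stable and unstable entropies differ \cite{MP}. These results rely either on a model for the dynamics of center leaves or on an entropy gap that excludes zero exponents. In general $E^c$ need not be tangent to a foliation, center arcs may be stretched without bound in both time directions, and the invariance principle of \cite{CP} does not apply.

We show that the bound two needs none of this structure. It follows from recurrence and the absence of proper compact $su$-saturated sets.

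\section{Statement of results}

\begin{theorem}\label{main}
Let $f$ be a non-wandering $C^1$ partially hyperbolic diffeomorphism of a closed connected manifold $M$, with $\dim E^c=1$. Then at least one of the following occurs:
\begin{enumerate}
\item $f$ has a unique m.m.e.;
\item $f$ has exactly two m.m.e.'s $\mu^-,\mu^+$, and $\lambda_c(\mu^-)<0<\lambda_c(\mu^+)$;
\item there is a non-empty compact invariant $su$-saturated set different from $M$.
\end{enumerate}
\end{theorem}

In case (3) the boundary of the set is laminated by hypersurfaces tangent to $E^s\oplus E^u$ \cite[Proposition A.3]{RHRHU}. This lamination takes the place of the $su$-torus of \cite{RT}. Accessibility excludes it, so we obtain:

\begin{corollary}\label{cor}
Every accessible $C^1$ partially hyperbolic diffeomorphism with one-dimensional center which is transitive, or preserves a volume, satisfies (1) or (2).
\end{corollary}

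In particular, neither of the two phenomena asked about in \cite{RT} occurs for accessible non-wandering maps, whatever the dynamics along the center.

Fenley and Potrie proved that a non-wandering partially hyperbolic diffeomorphism of a closed $3$-manifold whose fundamental group is not virtually solvable is a collapsed Anosov flow \cite{FP2}, and hence accessible \cite{FP1}. This gives a statement that includes the dynamically incoherent examples.

\begin{corollary}
Let $M$ be a closed $3$-manifold whose fundamental group is not virtually solvable. Every non-wandering partially hyperbolic diffeomorphism of $M$ satisfies (1) or (2).
\end{corollary}

The first step of the proof is an estimate that does not use accessibility. We write $\mathcal F^*_r(x)$ for the closed ball of radius $r$ in the leaf of $x$.

\begin{theorem}\label{growth}
Suppose that $f$ is transitive and preserves an orientation of $E^c$. There is $C>0$ such that $\vol f^n(\Fu_1(x))$ and $\vol f^{-n}(\Fs_1(x))$ are at most $Ce^{nh}$ for all $x\in M$ and $n\ge0$. Moreover, one of these two quantities is at least $C^{-1}e^{nh}$ for all $x$ and $n$.
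\end{theorem}

\begin{addendum}\label{add}
If (3) fails in Theorem \ref{main}, the conclusion of Theorem \ref{growth} holds. If moreover (2) occurs, the lower bound holds for both foliations.
\end{addendum}

Two-sided bounds of this kind are the hypothesis of homogeneous exponential growth in the work of Buzzi, Shi, Yang and Yang \cite{BSYY} on one-dimensional expanding foliations.

To prove Theorem \ref{main} we distinguish two cases:
\begin{itemize}
\item The lower bound fails for one foliation, say $\Fu$. We show that backward iteration packs any number of prescribed stable leaves into one small box. The upper bound then leaves room for only one m.m.e.\ with $\lambda_c\ge0$, and we show that there is none with $\lambda_c<0$.
\item The lower bound holds for both. Then the support of every m.m.e.\ is saturated by a strong foliation. We show that two m.m.e.'s of the same sign produce a proper compact $su$-saturated set.
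\end{itemize}
In both cases we use the points where center arcs leave a stable manifold. They replace the twin measures of \cite{RHRHTU}, whose construction uses compact center leaves.

Section \ref{examples} shows that (1) and (2) both occur and that neither hypothesis can be dropped. We prove no rigidity statement for a non-hyperbolic m.m.e., and we leave open the following.

\begin{question}
Can (3) be replaced by the existence of a closed hypersurface tangent to $E^s\oplus E^u$?
\end{question}

\section{Center arcs and conditional measures}

Until Section \ref{end} we assume that \emph{$f$ is transitive and preserves an orientation of $E^c$}. Thus a residual set of points have dense forward and backward orbits. The assumption also holds for $f^{-1}$ and for the opposite orientation, and we use the resulting symmetric statements freely. The letters $c,C$ denote positive constants, independent of $n$, which may change from line to line.

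\subsection{Local geometry}

Choose a metric for which $\|Df|E^s\|$ and $\|Df^{-1}|E^u\|$ are at most $\lambda<1$ and the three bundles are almost orthogonal. Multiply it by a large constant. Then every ball of radius $10^4$ has coordinates in which the metric is as close as we wish to the Euclidean one, and the bundles are as close as we wish to three orthogonal coordinate subspaces. We call the center axis vertical. We write $d^s,d^u$ for the distances in the leaves, and $\mathcal F^*_r(A)=\bigcup_{x\in A}\mathcal F^*_r(x)$. Fix $\eps_0\in(0,1)$ such that $f^{\pm1}$ sends points at leaf distance at most $\eps_0$ to points at leaf distance at most $1$.

A \emph{center arc} is a $C^1$ arc tangent to $E^c$. It is \emph{positive} if it follows the orientation. By Peano's theorem center arcs pass through every point and can be prolonged indefinitely, perhaps in many ways. Positive arcs can be concatenated, and arcs of bounded length form a compact set.

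If $\gamma$ is a center arc of length $2r\le2000$, then $\Fu_r(\gamma)$ is a $C^1$ disc tangent to $E^c\oplus E^u$ \cite[Proposition 3.4]{BBI}. Transversality gives the following, and the same with $s$ and $u$ exchanged.
\begin{enumerate}
\item[(L)] If $x$ is the midpoint of $\gamma$ and $d(x,y)\le r/2$, then $\Fu_r(\gamma)$ meets $\Fs_r(y)$ in exactly one point. That point is within $2d(x,y)$ of $x$, and the center, unstable and stable arcs leading from $x$ through it to $y$ each have length at most $2d(x,y)$.
\end{enumerate}

For $r=1000$ we call $\Sigma=\Fu_r(\gamma)$ a \emph{plaque based at $x$}, and we write $\Sigma(t)$ for its points at distance less than $t$ from $x$. The discs $\Fu_r(z)$, $z\in\gamma$, are the \emph{levels} of $\Sigma$. They are ordered by $\gamma$. Each point of $\Sigma(500)$ lies on a center arc in $\Sigma$ that crosses every level once. By (L), points near $x$ have a \emph{stable projection} to $\Sigma$. Distinct points of $\Sigma$ are never joined by a stable arc of length at most $100$.

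The \emph{wall} of $y$ is $H(y)=\Fs_{100}(\Fu_{100}(y))$. By (L), a positive center arc of length $200$ with midpoint $x\in B(y,50)$ meets $H(y)$ exactly once. We say that $x$ is \emph{below}, \emph{on} or \emph{above} $H(y)$ according as this happens after, at or before $x$. Concatenating halves of two arcs shows that the choice of arc does not matter. Being below and being above are open conditions. Hence the position with respect to $H(y)$ is constant along short stable arcs in $B(y,50)$.

\begin{lemma}\label{dense}
If $X$ contains a disc tangent to $E^c\oplus E^u$ or to $E^s\oplus E^c$, then $\bigcup_{j\in\mathbb Z}f^j(X)$ is dense.
\end{lemma}

\begin{proof}
In the first case $\Fs_1(X)$ has interior, so it contains a point with dense forward orbit. This point is forward asymptotic to a point of $X$. The second case is symmetric.
\end{proof}

\subsection{Counting}

For a bounded subset $A$ of an unstable leaf, let $U_n(A)$ be the largest cardinality of a subset of $f^n(A)$ that is $1$-separated for $d^u$. Put
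\[
\oU_n=\sup_xU_n(\Fu_1(x)),\qquad \uU_n=\inf_xU_n(\Fu_1(x)).
\]
Define $S_n,\oS_n,\uS_n$ in the same way with $f^{-1}$ and $\Fs$. Changing the separation constant or the radius, or shifting $n$ by a fixed amount, changes these quantities by bounded factors. (For the radius, use that a fixed iterate of a small disc contains a large one.) Covering and packing by unit discs give
\begin{equation}\label{mult}
U_{n+k}(A)\le U_n(A)\,\oU_k,\qquad \uU_{n+k}\ge c\,\uU_n\uU_k .
\end{equation}
Two points of a unit disc whose $n$-th iterates are $1$-separated are at distance at least $\eps_0/2$ in $M$ at some time in $[0,n]$. So $\limsup\frac1n\log\oU_n\le h$, and the second inequality in \eqref{mult} yields
\begin{equation}\label{min}
\uU_n\le Ce^{nh},\qquad\text{and likewise}\qquad \uS_n\le Ce^{nh}.
\end{equation}
We call $f$ \emph{$u$-homogeneous} if $ce^{nh}\le\uU_n\le\oU_n\le Ce^{nh}$ for all $n\ge0$. We call it \emph{$s$-homogeneous} if $f^{-1}$ is $u$-homogeneous.

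Given a plaque $\Sigma$ and $n\ge0$, let $N=f^n(\Sigma)$ and $N'=f^n(\Sigma(500))$, and let $d_N$ be the path distance in $N$. A set $P\subset\Sigma(500)$ is \emph{$n$-separated} if the points of $f^n(P)$ are at mutual $d_N$-distances greater than $2$.

\begin{lemma}\label{sheet}
\begin{enumerate}
\item[(a)] Let $a\in N'$ be joined to $b$ by a path in $N$ of diameter at most $10$ in $M$. Then $d_N(a,b)\le2d(a,b)$. If $a,b$ come from the same level, then $d^u(a,b)\le 2d(a,b)$. If $b\in\Fs_{100}(a)$, then $b=a$.
\item[(b)] Consider two paths in $N'$ at uniform distance at most $1$ in $M$. If their $d_N$-distance is at most $8$ at one time, it is at most $2$ at all times.
\item[(c)] For every $R$ there is $\kappa$, independent of $\Sigma$ and $n$, with the following property. Let $P$ be $n$-separated, and let every point of $f^n(P)$ be joined to a set $Z$ by a path in $N'$ of length at most $R$. If $Z\subset N$ has $d_N$-diameter at most $8$, then $\#P\le\kappa$. If $Z=f^n(\Fs_{100}(A))$, where $A\subset\Fu_{100}(y)$, $y$ is within $50$ of the base point and $2000\lambda^n\le1$, then $\#P\le\kappa\,U_n(A)$.
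\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take a center arc $\beta\subset\Sigma$ through $f^{-n}(a)$ that crosses all levels. Let $\beta'$ be the part of $f^n(\beta)$ within length $20$ of $a$. The set $\Fu_{20}(\beta')$, which we call the \emph{sheet} at $a$, is a neighborhood of $a$ in $N$. Its relative boundary is at distance more than $10$ from $a$, so it contains the path. It meets the image of each level in at most one unstable disc. The three claims now follow from transversality.

(b) The $d_N$-distance is continuous in time and, by (a), takes no value in $(2,8]$.

(c) Paths of length at most $R$, parametrized on $[0,1]$ with constant speed, can be split into finitely many classes of uniform diameter at most $1$. In the first case, (b) shows that each class contains the path of at most one point of $P$. In the second case, cover $f^n(A)$ by $U_n(A)$ unit unstable discs centered in $f^n(A)$. A radius of such a disc, pulled back, projected stably to $\Sigma$ and pushed forward, becomes a path in $N'$ of diameter at most $1+2000\lambda^n\le2$. By (a), the projection of the disc has $d_N$-diameter at most $8$, and the first case applies.
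\end{proof}

By (a), a subset of $\Sigma(500)$ lying in one level is $n$-separated if its image is $10$-separated for $d^u$.

The next construction detects long center arcs. Given $\delta\in(0,1/4)$, choose a finite $\delta/4$-dense set $\{y_l\}$ in $M$ and put $E=\bigcup_l\Fs_1(y_l)$. Let $F_{n,l}$ be a maximal $1$-separated subset of $f^{-n}(\Fs_2(y_l))$ for $d^s$. Writing $\mathbf 1_y$ for the Dirac mass at $y$, put
\begin{equation}\label{tau}
\tau_n=e^{-nh}\sum_l\sum_{y\in F_{n,l}}\mathbf 1_y .
\end{equation}

\begin{lemma}\label{wide}
Let $A\subset\Sigma(100)$ lie in one level. Suppose that each $p\in A$ is the origin of a center arc in $\Sigma(100)$ whose image under $f^n$ has length at most $2\delta$ and contains an arc $\gamma_p$ of length $\delta$. Then $\Sigma\cap f^{-n}(E)$ contains at least $c\,U_n(A)$ points of $\bigcup_p\Fu_{\lambda^n}(f^{-n}\gamma_p)$, where $c$ depends only on $f$.
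\end{lemma}

\begin{proof}
Choose an $n$-separated set $P\subset A$ with $\#P\ge c\,U_n(A)$. By (L), $\Fu_\delta(\gamma_p)\subset N$ meets $E$. The intersection point is within $d_N$-distance $3\delta<1$ of $f^n(p)$, so different $p\in P$ give different points.
\end{proof}

\subsection{Conditional measures and supports}

The only input that is sensitive to the regularity of $f$ is the following. The partition comes from the construction of \cite{LS}. The equality is due to Ledrappier and Young \cite{LY} for $C^2$ maps, and to Gan, Tong and Yang \cite{GTY} for $C^1$ maps.

\begin{theorem}\label{LY}
Let $\mu$ be ergodic with $\lambda_c(\mu)\le0$. There is a measurable partition $\xi$ with Borel graph, refined by $f^{-1}\xi$, such that for almost every $x$ the atom $\xi(x)\subset\Fu_1(x)$ is a neighborhood of $x$ in its leaf, and $H_\mu(f^{-1}\xi\mid\xi)=h_\mu(f)$.
\end{theorem}

Let $\mathcal A$ be a finite partition of $M$ with diameter at most $1/10$ and $\mu$-null boundaries. Let $\eta$ be the measurable partition with atoms $\eta(x)=\mathcal A(x)\cap\Fu_1(x)$. A bounded subset $A$ of a leaf meets at most $\#\mathcal A\cdot U_n(A)$ atoms of $f^{-n}\eta$. The next lemma compares entropy with the number of atoms, an idea also used in \cite[Section 3]{BSYY}.

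\begin{lemma}\label{count}
Let $\mu$ be an m.m.e.\ with $\lambda_c(\mu)\le0$. Then $\oU_n\ge ce^{nh}$. Suppose in addition that $\oU_n\le Ce^{nh}$. Then for every $\theta>0$ there is $c>0$ such that, for every $n$ and every Borel set $Q$ with $\mu(Q)\ge\theta$, some atom of $\eta$ satisfies $U_n(Q\cap\eta(x))\ge ce^{nh}$.
\end{lemma}

\begin{proof}
Let $\mu^\xi_x,\mu^\eta_x$ be the conditional measures. By Birkhoff's theorem, $-\frac1n\log\mu^\xi_x((f^{-n}\xi)(x))\to h$. The sets $B_n(x)=f^{-n}(\Fu_1(f^nx))$ decrease with $n$. For a suitable fixed $j$, the inclusion $B_{n+j}(x)\subset(f^{-n}\xi)(x)$ holds at the return times $n$ of $x$ to a set of positive measure, and the ratios of consecutive return times tend to $1$. Hence $\liminf-\frac1n\log\mu_x^\xi(B_n(x))\ge h$. The same holds for $\mu_x^\eta$, which is proportional to $\mu^\xi_x$ near $x$.

Put $I_n(x)=-\log\mu^\eta_x((f^{-n}\eta)(x))$. Since $(f^{-n}\eta)(x)\subset B_n(x)$, Fatou's lemma gives $\liminf\frac1n\int I_n\,d\mu\ge h$. The sequence $\int I_n\,d\mu=H_\mu(f^{-n}\eta\mid\eta)$ is subadditive. Therefore
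\[
nh\le\int I_n\,d\mu\le\log(\#\mathcal A\cdot\oU_n)\qquad\text{for all }n,
\]
which is the first claim.

If $\oU_n\le Ce^{nh}$, counting atoms gives $\mu\{I_n>nh+t\}\le Ce^{-t}$. Thus $\int(I_n-nh)^+d\mu\le C$, and by the last display $\int(nh-I_n)^+d\mu\le C$. For $t=2C/\theta$, the set $Q\cap\{I_n\ge nh-t\}$ has measure at least $\theta/2$. So it has conditional measure at least $\theta/2$ in some atom of $\eta$. There it meets at least $\frac\theta2e^{nh-t}$ atoms of $f^{-n}\eta$.
\end{proof}

Now suppose that $f$ is $u$-homogeneous. We use the Carath\'eodory construction of Margulis-type measures, as in \cite{CPZ}. For a subset $A$ of an unstable leaf let
\[
m(A)=\lim_{k\to\infty}\inf\Big\{\sum_ie^{-n_ih}: A\subset\bigcup_if^{-n_i}(D_i),\ n_i\ge k\Big\},
\]
where the $D_i$ are open unit unstable discs. This is a Borel measure on each leaf, and $m(fA)=e^hm(A)$. In a foliation box, the mass of a compact set is an increasing limit of upper semicontinuous functions of the leaf, so $m$ depends measurably on the leaf.

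Clearly $m(\Fu_1(x))\le C$. For a finite cover of $\Fu_1(x)$ as above and large $n$, we have $ce^{nh}\le\sum_i\oU_{n-n_i}\le C\sum_ie^{(n-n_i)h}$. Hence $m(\Fu_1(x))\ge c$, and the same holds for any fixed radius. It follows that
\begin{equation}\label{mU}
c\,m(A)\le e^{-nh}U_n(A)\le C\,m\big(f^{-n}\Fu_1(f^nA)\big).
\end{equation}

A point is \emph{generic} for $\mu$ if its forward empirical measures converge to $\mu$. An unstable leaf is \emph{$\mu$-typical} if $m$-almost all its points are generic for $\mu$ and lie in $\supp\mu$. The following is Ledrappier's argument \cite{Le}; compare \cite{BFT}.

\begin{lemma}\label{typical}
If $f$ is $u$-homogeneous and $\mu$ is an m.m.e.\ with $\lambda_c(\mu)\le0$, then almost every point lies on a $\mu$-typical leaf. In particular $\supp\mu$ is $u$-saturated.
\end{lemma}

\begin{proof}
Let $q(x)=m(\xi(x))\in(0,\infty)$ and $m_x=m|_{\xi(x)}/q(x)$. Then
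\[
0\le-\log m_x((f^{-n}\xi)(x))=nh+\log q(x)-\log q(f^nx).
\]
A coboundary that is bounded below has zero integral. So the integral of this function is $nh=H_\mu(f^{-n}\xi\mid\xi)$. The ratio $m_x((f^{-n}\xi)(x))/\mu_x^\xi((f^{-n}\xi)(x))$ thus has integral at most $1$, while its logarithm has integral $0$. By Jensen's inequality it equals $1$ almost everywhere. The diameters of the atoms of $f^{-n}\xi$ tend to $0$, so $\mu^\xi_x=m_x$.

The first claim follows, since $\Fu(x)=\bigcup_{n\ge0}f^n(\xi(f^{-n}x))$ for almost every $x$. As $m$ charges every unstable disc, typical leaves are contained in $\supp\mu$. They are dense in it, which gives the second claim.
\end{proof}

\section{Proof of results}

\subsection{Proof of Theorem \ref{growth}}

\begin{definition}
We say that $f$ has the \textbf{stacking property} if the following holds for any non-empty invariant $u$-saturated sets $Y_1,\dots,Y_k$. There are points $z_i\in Y_i$, at mutual distances at most $14$, such that every positive center arc of length $200$ with midpoint within $20$ of one of them meets $H(z_1),\dots,H(z_k)$ at strictly increasing times.
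\end{definition}

Theorem \ref{growth} follows from the next proposition, because volumes of iterated discs are comparable to the counts $U_n$ and $S_n$.

\begin{proposition}\label{dicho}
We have $\oU_n,\oS_n\le Ce^{nh}$. If $f$ is not $u$-homogeneous, then it is $s$-homogeneous and $f^{-1}$ has the stacking property.
\end{proposition}

A \emph{$cu$-path} is a finite concatenation of positive center arcs and $C^1$ unstable arcs. A point of $N=f^n(\Sigma)$ is \emph{$R$-deep} if every $cu$-path in $N$ of length at most $R$ that starts at it stays in $f^n(\Sigma(7))$.

Fix a non-principal ultrafilter $\omega$ on $\mathbb N$. ``For most $n$'' means for a set of $n$ belonging to $\omega$. We use $\omega$ only for the pigeonhole principle: if a finite sum of non-negative sequences has positive $\omega$-limit, then so does one of its terms.

\begin{lemma}\label{reach}
Let $\Sigma_n$ be plaques and $P_n\subset\Sigma_n$ non-empty finite sets. Suppose that all points of $f^n(P_n)$ are $R_n$-deep in $N_n=f^n(\Sigma_n)$, where $\lim_\omega R_n=\infty$. Given $y\in M$, there are $j\in\mathbb Z$ and $R,b,\theta>0$ such that, for most $n$, a proportion at least $\theta$ of the points $p\in P_n$ satisfy the following.

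For every $y'\in B(y,1/10)$, a $cu$-path in $N_n$ of length at most $R$ joins $f^n(p)$ to $f^{-j}(\Fs_1(y'))$. It has at least one center piece, and all its center pieces have length at least $b$.
\end{lemma}

\begin{proof}
An \emph{$\eps$-copy} of a $cu$-path $\alpha$ is a $cu$-path with pieces of the same types, each $\eps$-close to the corresponding piece of $\alpha$ both as a parametrized curve and in length. Call $\alpha$ \emph{popular} if, for every $\eps>0$, the proportion of $p\in P_n$ such that $f^n(p)$ is the origin of an $\eps$-copy of $\alpha$ in $N_n$ has positive $\omega$-limit.

By compactness of $M$, some constant path is popular. Initial parts of popular paths are popular. Since the points are $R_n$-deep, for most $n$ a copy can be prolonged inside $N_n$ by any unstable arc of a fixed length, and by some positive center arc of a fixed length. Continuity of $\Fu$ then shows that a popular path followed by \emph{any} unstable arc is popular. Compactness of the set of center arcs of given length shows that a popular path followed by \emph{some} positive center arc of that length is popular. Hence the set $X$ of endpoints of popular paths contains a disc tangent to $E^c\oplus E^u$.

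Let $y^-$ be the origin of a positive center arc of length $1$ ending at $y$. By Lemma \ref{dense}, some $f^j(X)$ meets $B(y^-,1/100)$. So there is a popular path ending with a center arc $\gamma$ such that $f^j(\gamma)$ has length $2$ and its midpoint is within $1/20$ of $y$.

Fix a small $\eps$, and let $\gamma'$ be the last piece of an $\eps$-copy of this path. By (L), $\Fs_1(y')$ meets $\Fu_1(z)$ for a point $z\in f^j(\gamma')$ within length $1/2$ of its midpoint. Stop the copy at $f^{-j}(z)$ and add the corresponding unstable arc.
\end{proof}

Stable projection between plaques does not preserve levels. The next lemma says that it preserves their order along paths that are bounded at a late time.

\begin{lemma}\label{order}
Given $R>0$ and $b\in(0,1)$, the following holds for all large $n$. Let $\Sigma,\Sigma^*$ be plaques whose base points are within $27$ of each other, and let $\pi:\Sigma(7)\to\Sigma^*$ be the stable projection. Let $\alpha\subset f^n(\Sigma(7))$ be a $cu$-path of length at most $R$, with at least one center piece and with all center pieces of length at least $b$. Then $\pi\circ f^{-n}$ sends the origin of $\alpha$ to a strictly lower level than its endpoint.
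\end{lemma}

\begin{proof}
By cutting the center pieces, we may assume that $\alpha$ consists of one unstable arc, possibly trivial, and one center arc of length in $[b/2,1]$. The two orders are symmetric. Say that the unstable arc goes from $a$ to $a'$ and the center arc from $a'$ to $a''$.

The map $\pi_n=f^n\circ\pi\circ f^{-n}$ moves points by at most $100\lambda^n$. By uniform continuity of $\Fu$, there is an unstable arc in $f^n(\Sigma^*)$ that starts at $\pi_n(a)$ and stays $o(1)$-close to the unstable piece of $\alpha$, hence to its image under $\pi_n$. Here $o(1)$ depends only on $n$ and $R$. By Lemma \ref{sheet}(b), its endpoint $e$ lies in the sheet at $\pi_n(a')$. So does $\pi_n(a'')$.

In this sheet the unstable discs are almost horizontal. The points $e$ and $\pi_n(a'')$ are $o(1)$-close to $a'$ and $a''$, which are the ends of an almost vertical positive arc of length at least $b/2$. So $\pi_n(a'')$ lies on a higher disc than $e$. Finally, $e$ and $\pi_n(a)$ come from the same level.
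\end{proof}

\begin{proof}[Proof of Proposition \ref{dicho}]
Put $G_n=\max(\oU_n,\oS_n)$. Lemma \ref{count}, applied to $f$ or $f^{-1}$ and to any m.m.e., gives $G_n\ge ce^{nh}$. Call a sequence $(a_n)$ \emph{large} if $\lim_\omega a_n/G_n>0$. We distinguish two cases.

\smallskip
\emph{Case 1. There are plaques $\Sigma_n$ and $n$-separated sets $P_n\subset\Sigma_n$, with $\#P_n$ large, whose images are $R_n$-deep for one of the two orientations, with $\lim_\omega R_n=\infty$.} We may assume that the orientation is the given one. We show that $\uS_n$ is large and that $f^{-1}$ has the stacking property.

Choose $y_n$ with $S_n(\Fs_1(y_n))=\uS_n$. Apply Lemma \ref{reach} to $y=\lim_\omega y_n$, with $y'=y_n$. By Lemma \ref{sheet}(c), the stable disc $E_n=f^{-j}(\Fs_1(y_n))$ meets $N_n$ in at least $\theta\#P_n/\kappa$ points. Their preimages under $f^n$ lie in $\Sigma_n$, so they are $1$-separated for $d^s$. Hence $S_n(E_n)$ is large, and so is $\uS_n$.

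Now let $Y_1,\dots,Y_k$ be non-empty, invariant and $s$-saturated. Apply Lemma \ref{reach} to one point of each $P_n$, with $y'=y\in Y_1$. For most $n$ we reach a point $a^1_n\in N_n\cap Y_1$, which is $(R_n-R)$-deep. Apply the lemma again to these points and to $y\in Y_2$, and so on. We obtain points $a_n^i\in Y_i$ in $f^n(\Sigma_n(7))$. Consecutive ones are joined by $cu$-paths as in Lemma \ref{order}, with $R$ and $b$ independent of $n$.

Fix such an $n$, sufficiently large, and put $z_i=f^{-n}(a_n^i)$. Let $\gamma^*$ be a positive center arc of length $200$ with midpoint within $20$ of some $z_i$. Prolong it to define a plaque $\Sigma^*$. The wall of $z_i$ for $f^{-1}$ is $\Fu_{100}(\Fs_{100}(z_i))$, and $\gamma^*$ meets it at the level of $\pi(z_i)$. By Lemma \ref{order} these levels increase strictly. This is the stacking property for $f^{-1}$.

\smallskip
\emph{Case 2. There are no such sets.} We show that $\uU_n$ is large. First we prove:
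\begin{enumerate}
\item[$(*)$] Let $P_n\subset\Sigma_n$ be $n$-separated, with $\#P_n$ large. If $P_n$ and a point $y_n$ are within $2$ of the base point of $\Sigma_n$, then $U_n(\Fu_{100}(y_n))$ is large.
\end{enumerate}
Since Case 1 fails, there is $R$ such that, for most $n$, at least half of the points of $f^n(P_n)$ are $R$-deep for neither orientation. Let $f^n(p)$ be one of them, and suppose that $p$ is below $H(y_n)$. Some $cu$-path in $N_n$ of length at most $R$ goes from $f^n(p)$ to the boundary of $f^n(\Sigma_n(7))$. Stop it when it first gets there. The unstable pieces of its preimage have total length at most $\lambda^nR$. So the preimage is almost vertical, ends above $H(y_n)$, and therefore crosses $H(y_n)$. If $p$ is above the wall, use the other orientation; if it is on the wall, use the constant path. Lemma \ref{sheet}(c) now gives $(*)$.

Let $\Lambda$ be the set of points $x$ such that every neighborhood of $x$ contains sets $A_n$, each inside a unit unstable disc, with $U_n(A_n)$ large. This set is closed and invariant. By the pigeonhole principle, if $U_n(\Fu_{100}(y_n))$ is large, then $\Lambda$ meets $\Fu_{100}(\lim_\omega y_n)$.

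The set $\Lambda$ is not empty. This is clear if $\oU_n$ is large. Otherwise $\oS_n$ is large. Then there are unit stable discs $E_n$ and subsets of $f^{-n}(E_n)$ of large cardinality that are $10$-separated for $d^s$ and lie in balls $B(x_n,1)$. Project them stably to plaques based at $x_n$. The projections are distinct, and their $n$-th iterates lie in a stable disc of radius $3$. So they are $n$-separated by Lemma \ref{sheet}(a), and $(*)$ applies.

Let $x\in\Lambda$, and take sets $A_n\subset B(x,1/2)$ as in the definition. Apply $(*)$ to plaques based at points of $A_n$. It shows that $U_n(\Fu_{100}(y_n))$ is large for \emph{every} sequence $y_n\in B(x,1)$. Taking $y_n$ constant and with dense backward orbit, we find a point of $\Lambda$ with dense backward orbit. Hence $\Lambda=M$. Now let $y_n$ minimize $U_n(\Fu_{100}(\cdot))$ and take $x=\lim_\omega y_n$. We conclude that $\uU_n$ is large.

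\smallskip
\emph{Conclusion.} For every $\omega$, one of $\uU_n,\uS_n$ is large. Therefore $G_n\le C\max(\uU_n,\uS_n)$ for all $n$, and \eqref{min} gives $G_n\le Ce^{nh}$.

If $\uU_n$ is large for some $\omega$, then $\uU_k\ge ce^{kh}$ for infinitely many $k$. The inequality $\uU_k\le\uU_n\oU_{k-n}$ then gives $\uU_n\ge ce^{nh}$ for every $n$, so $f$ is $u$-homogeneous. The same holds for $\uS_n$. Thus, if $f$ is not $u$-homogeneous, Case 1 occurs, and the proposition follows.
\end{proof}

\subsection{Separating two maximal measures}

Typical leaves of different measures must move apart under iteration. We show that this uses a definite part of the available growth. For $d(x,x')\le14$, let $J(x,x')$ be the union of the center arcs of length at most $30$ that go from $\Fu_1(x)$ to $H(x')$. This set is compact.

\begin{proposition}\label{sep}
Let $f$ be $u$-homogeneous, and let $\mu\neq\mu'$ be m.m.e.'s with $\lambda_c\le0$. There is a finite Borel measure $\tau$ on $M$ such that
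\[
\tau\big(\Fs_1(J(x,x'))\big)\ge1
\]
whenever $d(x,x')\le14$, the leaf $\Fu(x)$ is $\mu$-typical and $\Fu(x')$ is $\mu'$-typical.
\end{proposition}

\begin{proof}
Choose a continuous $\varphi:M\to[0,1]$ with $|\int\varphi\,d\mu-\int\varphi\,d\mu'|=5a>0$. Choose $\delta\in(0,1/4)$ such that $\varphi$ varies by at most $a$ at scale $2\delta$. The measures $\tau_n$ of \eqref{tau} have bounded mass, by Proposition \ref{dicho}.

Let $D=\Fu_1(x)$ and $J=J(x,x')$, and let $\Sigma$ be a plaque based at $x$. Each $z\in D$ is joined to $H(x')$ by a center arc in $\Sigma$ of length at most $30$. Let $A_k$ be the closed set of points $z$ for which some such arc has $k$-th iterate of length at least $\delta$. By Lemma \ref{wide} and \eqref{mU}, $\Sigma\cap f^{-k}(E)$ has at least $ce^{kh}m(A_k)$ points within $\lambda^k$ of $J$. Each is within stable distance $1$ of a point of some $F_{k,l}$, and these points are distinct. So, for every neighborhood $V$ of $\Fs_1(J)$,
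\begin{equation}\label{V}
\tau_k(V)\ge c\,m(A_k)\qquad\text{for all large }k .
\end{equation}

Let $D_n$ be the set of points $z\in D\setminus A_n$ that lie in at most $an$ of the sets $A_0,\dots,A_{n-1}$, and at which the $n$-th Birkhoff average of $\varphi$ is within $a$ of $\int\varphi\,d\mu$. We claim that $m(D_n)\to0$.

For each $z\in D$ choose one of the arcs above. It ends in $\Fs_{100}(w(z))$ for some $w(z)\in\Fu_{100}(x')$. Let $z\in D_n$ and $w'\in f^{-n}\Fu_1(f^nw(z))$. Then $d(f^kz,f^kw')\le2\delta$ for all $k<n$, with at most $an+O(1)$ exceptions. For large $n$, the Birkhoff average at $w'$ therefore differs from $\int\varphi\,d\mu'$ by at least $a$. Since $\Fu(x')$ is $\mu'$-typical, the $m$-measure of the set of such $w'$ tends to $0$. By \eqref{mU}, $e^{-nh}U_n(w(D_n))\to0$. For $z\in D_n$ the $n$-th iterate of the chosen arc has length less than $\delta$. So Lemma \ref{sheet}(c) gives $U_n(D_n)\le C\,U_n(w(D_n))$, and the claim follows from \eqref{mU}.

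Since $\Fu(x)$ is $\mu$-typical, Markov's inequality now gives
\[
c\le m(D)\le m(A_n)+\frac1{an}\sum_{k<n}m(A_k)+o(1).
\]
By \eqref{V}, the measure $\tau_n+\frac1n\sum_{k<n}\tau_k$ gives mass at least $c'$ to $V$ for all large $n$. Here $c'>0$ is independent of $x$, $x'$ and $V$. Take for $\tau$ a weak accumulation point of these measures, divided by $c'$, and let $V$ shrink to the compact set $\Fs_1(J)$.
\end{proof}

\begin{corollary}\label{unique}
Let $f$ be $u$-homogeneous.
\begin{enumerate}
\item[(a)] At most one m.m.e.\ with $\lambda_c\le0$ has full support.
\item[(b)] If $f$ has the stacking property, it has at most one m.m.e.\ with $\lambda_c\le0$.
\end{enumerate}
\end{corollary}

\begin{proof}
Suppose that there are two such measures $\mu,\mu'$, and let $\tau$ be as above.

(a) Given $y\in M$, let $x,x'$ tend to $y$ through typical leaves of $\mu,\mu'$. Then $J(x,x')$ tends to $\Fu_1(y)$, so $\tau(\Fs_1(\Fu_1(y)))\ge1$. These sets are pairwise disjoint as $y$ runs over a short center arc. This contradicts the finiteness of $\tau$.

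(b) Apply the stacking property to $2k$ sets, taken alternately to be the unions of the $\mu$-typical and of the $\mu'$-typical leaves. Let $J_i=J(z_{2i-1},z_{2i})$. Each arc of $J_i$ goes from $H(z_{2i-1})$ to $H(z_{2i})$, and its prolongation meets all the walls in order. So $J_i$ is below $H(z_{2i+1})$, while $J_l$ is on or above it for $l>i$. Position is constant along short stable arcs, so the sets $\Fs_1(J_i)$ are disjoint. Hence $\tau(M)\ge k$ for every $k$, which is impossible.
\end{proof}

\subsection{Stable sets and their exits}

In this subsection $\mu$ is an m.m.e.\ with $\lambda_c(\mu)<0$. Let
\[
W(x)=\{y: d(f^nx,f^ny)\to0\text{ as }n\to+\infty\}.
\]
This set is $s$-saturated. Call a center arc \emph{contracted} if the lengths of its forward iterates tend to $0$.

Suppose that $x$ is generic for an ergodic measure with negative center exponent. The Birkhoff sums of the continuous function $\log\|Df|E^c\|$ at $x$ decrease linearly. By the usual induction on $n$, for all small $\delta>0$ we have:
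\begin{enumerate}
\item[(C$_\delta$)] a center arc of length at most $2\delta$ is contracted if its origin $y$ satisfies $d(f^nx,f^ny)\le\delta$ for all $n\ge0$.
\end{enumerate}
All points of $W(x)$ are generic too. So $W(x)$ is open along center arcs, and every compact center arc in $W(x)$ is contracted.

We shall need to choose a center arc $\gamma_x$, subject to an analytic condition, for each $x$ in a set of positive measure. The Jankov--von Neumann theorem \cite[Theorem 18.1]{Ke} gives a measurable choice. By the theorems of Lusin and Egorov, it is continuous on a compact set of generic points of positive measure, and any given convergence is uniform there. We call this \emph{selection}.

\begin{lemma}\label{transfer}
Let $\mu(Q)>0$, and let $C(x)\subset M$, $x\in Q$, be sets such that $d(f^nx,f^ny)\to0$ uniformly in $x\in Q$ and $y\in C(x)$. There are a compact set $Q_0\subset Q$ of positive measure and $c>0$ with the following property. If $Q'\subset Q_0$ is Borel with $\mu(Q')\ge\mu(Q_0)/2$, and a bounded subset $A$ of an unstable leaf meets $C(x)$ for every $x\in Q'$, then $U_n(A)\ge ce^{nh}$ for all $n$.
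\end{lemma}

\begin{proof}
Choose $n_0$ such that the distances above are less than $\eps_0/10$ for $n\ge n_0$. Choose $Q_0$ such that $f^j(Q_0)$ has diameter less than $\eps_0/10$ for $0\le j\le n_0$. Lemma \ref{count} gives $ce^{nh}$ points of $Q'$, in one atom of $\eta$, whose $n$-th iterates are $1$-separated.

Let $x,x'$ be two of them, and let $j\le n$ be the first time at which their unstable distance reaches $\eps_0$. Then $d(f^jx,f^jx')\ge\eps_0/2$, so $j>n_0$. For $y\in A\cap C(x)$ and $y'\in A\cap C(x')$ we get $d^u(f^ny,f^ny')\ge d(f^jy,f^jy')\ge\eps_0/4$.
\end{proof}

Define
\[
K(\mu)=\{y: W(x)\cap\Fu(y)=\emptyset\text{ for $\mu$-almost every }x\}.
\]

\begin{lemma}\label{K}
\begin{enumerate}
\item[(a)] $K(\mu)$ is compact, invariant and $u$-saturated. Almost every $W(x)$ is disjoint from it. In particular $K(\mu)\ne M$.
\item[(b)] If $K(\mu)=\emptyset$, then $f$ is $u$-homogeneous.
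\item[(c)] If $f$ is $u$-homogeneous, then $K(\mu)$ contains the support of every m.m.e.\ $\mu'\ne\mu$ with $\lambda_c(\mu')\le0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Invariance and saturation are clear. Let $y\notin K(\mu)$. By countable additivity and selection, there are $w\in\Fu(y)$, $\rho\in(0,1)$ and a compact set $Q$ of positive measure, with a continuous family of center arcs $\gamma_x\subset W(x)$, $x\in Q$, such that:
\begin{itemize}
\item $\gamma_x$ has length $2\rho$ and its midpoint is within $\rho/4$ of $w$;
\item the sets $C(x)=\Fs_1(\gamma_x)$ satisfy the hypothesis of Lemma \ref{transfer}.
\end{itemize}
By (L), if $d(w,w')<\rho/4$, then $\Fu_1(w')$ meets every $C(x)$. So $w'\notin K(\mu)$, and $U_n(\Fu_1(w'))\ge ce^{nh}$ with $c$ independent of $w'$. Every point near $y$ is at bounded unstable distance from such a $w'$. Hence $K(\mu)$ is closed, and (b) follows by compactness of $M$.

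Almost every $W(x)$ misses the leaves through a countable dense subset of $K(\mu)$. If it met $K(\mu)$, then by (L) it would meet one of these leaves. This completes (a).

For (c), the set $A=\Fu_1(w)\cap\bigcup_{x\in Q}C(x)$ is compact and satisfies $U_n(A)\ge ce^{nh}$. Letting $n\to\infty$ in \eqref{mU} gives $m(A)>0$. The points of $A$ are generic for $\mu$, so $\Fu(y)$ is not $\mu'$-typical. Thus all $\mu'$-typical leaves lie in $K(\mu)$.
\end{proof}

A point $z\notin W(x)$ is an \emph{upper exit} of $W(x)$ if it is the endpoint of a non-trivial positive center arc whose other points lie in $W(x)$. \emph{Lower exits} are defined with the opposite orientation.

\begin{proposition}\label{exit}
Let $f$ be $s$-homogeneous and let $Z$ be a Borel set. Suppose that $W(x)$ has an exit in $Z$ for a set of $x$ of positive measure. Then some m.m.e.\ $\nu$ with $\lambda_c(\nu)\ge0$ gives positive measure to a compact subset of $\Fs_3(Z)$.
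\end{proposition}

\begin{proof}
We may assume that the exits are upper exits and lie within $1/10$ of the base point of a plaque $\Sigma$. The stable projection of a short center arc $\alpha$ is the center arc $\Fs_1(\alpha)\cap\Sigma$. Projection preserves $W(x)$ and its complement. So, by countable additivity and selection, there are a level $D$ of $\Sigma$, a compact set $Q$ of positive measure, and a continuous family of positive center arcs $\alpha_x\subset\Sigma(2)$, $x\in Q$, such that:
\begin{itemize}
\item $\alpha_x$ goes from $y(x)\in D$ to $z(x)\in\Fs_1(Z)$;
\item $\alpha_x\setminus\{z(x)\}\subset W(x)$ and $z(x)\notin W(x)$;
\item $d(f^nx,f^ny(x))\to0$ uniformly on $Q$.
\end{itemize}
Let $Q_0$ be given by Lemma \ref{transfer} for $C(x)=\{y(x)\}$, and put $G=z(Q_0)$. Fix $\delta\in(0,1/4)$ such that (C$_\delta$) holds on a Borel set $B$ with $\mu(B)>1-\mu(Q_0)/4$. We use this $\delta$ in \eqref{tau}.

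Let $\eps>0$ be small, and let $G_\eps$ be the closed $2\eps$-neighborhood of $G$. Removing from $\alpha_x$ its final part of length $\eps$ leaves a contracted arc. So, for each large $k$, there is $Q'\subset Q_0$ with $\mu(Q')\ge\mu(Q_0)/2$ such that, for $x\in Q'$, this shortened arc has $k$-th iterate of length less than $\delta$, and $f^k(x)\in B$. The whole arc $\alpha_x$ is not contracted. By (C$_\delta$), $f^k(\alpha_x)$ is therefore longer than $2\delta$ when $k$ is large. Its part between lengths $\delta$ and $2\delta$ comes from points within $\eps$ of $z(x)$. Lemmas \ref{transfer} and \ref{wide} give
\[
\#\big(\Sigma\cap f^{-k}(E)\cap G_\eps\big)\ge c_1e^{kh}\qquad(k\ge k(\eps)),
\]
with $c_1$ independent of $\eps$.

Let $e$ be one of these points, and let $n\ge k$. The disc $\Fs_1(e)$ is contained in some $f^{-k}(\Fs_2(y_l))$. By $s$-homogeneity and maximality of $F_{n,l}$, at least $ce^{(n-k)h}$ points of $F_{n,l}$ are sent into $\Fs_2(e)$ by $f^{n-k}$. The discs $\Fs_2(e)$ are pairwise disjoint. Hence
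\[
(f^{n-k}_*\tau_n)(\Fs_2(G_\eps))\ge c_2\qquad(k(\eps)\le k\le n),
\]
with $c_2>0$ independent of $\eps$. Any accumulation point $\hat\nu$ of $\frac1n\sum_{i<n}f^i_*\tau_n$ is thus an invariant measure with $\hat\nu(\Fs_2(G))\ge c_2$.

Each $F_{n,l}$ has cardinality comparable to $e^{nh}$, and any two of its points are at distance at least $\eps_0/2$ at some time in $[0,n]$. By Misiurewicz's proof of the variational principle \cite[Theorem 8.6]{W}, limits of the averaged uniform measures on such sets have entropy $h$. So almost every ergodic component of $\hat\nu$ is an m.m.e., and one of them, $\nu$, charges $\Fs_2(G)$.

Some $z(x)$ is then generic for $\nu$. If $\lambda_c(\nu)<0$, the short center arcs through $z(x)$ would be contracted, and $z(x)$ would belong to $W(x)$. Hence $\lambda_c(\nu)\ge0$.
\end{proof}

\begin{proposition}\label{chain}
Let $f$ be $s$-homogeneous, and suppose that $K=K(\mu)$ is not empty.
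\begin{enumerate}
\item[(a)] $K$ lies in the closure of the union of the supports of the m.m.e.'s with $\lambda_c\ge0$. In particular there is such an m.m.e.
\item[(b)] If there is only one, $\nu$, then $K=\supp\nu$. In particular $K$ is $su$-saturated.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\widehat K$ be the union of the stable leaves that meet $K$. It contains $H(y)$ for every $y\in K$, and almost every $W(x)$ is disjoint from it.

(a) Let $y\in K$ and let $\eps>0$ be small. Let $V$ be the open set of points of $B(y,\eps)$ that are below $H(y)$. For generic $x$, Lemma \ref{dense} shows that some $W(f^jx)$ meets $V$. So $W(x)$ meets $V$ for a set of $x$ of positive measure. A positive center arc starting in $V\cap W(x)$ reaches $H(y)$ within length $2\eps$. Hence $W(x)$ has an upper exit in $B(y,4\eps)$. By Proposition \ref{exit}, the support of an m.m.e.\ with $\lambda_c\ge0$ meets $\Fs_3(B(y,4\eps))$. That support is $s$-saturated, by Lemma \ref{typical} for $f^{-1}$, so it meets $B(y,4\eps)$.

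(b) By (a), $K\subset\supp\nu$. It remains to prove that $\nu(K)=1$. Suppose instead that $\nu(K)=0$. Then $\nu(\widehat K)=0$, because recurrent points of $\widehat K$ lie in $K$.

Apply Proposition \ref{exit} to the $s$-saturated set of points that are not generic for $\nu$. It shows that, for almost every $x$, all exits of $W(x)$ are generic for $\nu$. By the proof of (a), its symmetric version and ergodicity, almost every $W(x)$ has exits of both kinds.

Call a center arc \emph{free} if its interior misses $\widehat K$. A limit of free arcs is free. Indeed, if an interior point of an arc lies in $\widehat K$, a forward iterate of the arc crosses a wall $H(y)$ with $y\in K$, and such a crossing persists for nearby arcs. Let $\ell(z)\in[0,\infty]$ be the supremum of the lengths of the free positive arcs starting at $z$. Then $\ell$ is upper semicontinuous, and $\{\ell=\infty\}$ is closed and invariant.

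We claim that $\ell=\infty$ on $\supp\nu$. Otherwise $\ell$ is finite at every point generic for $\nu$. Take a typical $x$ and a lower exit $z$ of $W(x)$. Prolong the positive arc that leaves $z$ inside $W(x)$. Since $\ell(z)<\infty$, it reaches an upper exit $z'$. We get a free arc $\alpha$ whose endpoints $z,z'$ are generic for $\nu$ and whose interior points are generic for $\mu$.

Let $\vartheta$ be an accumulation point of the empirical measures of the sequence
\[
\big(f^jz,\ f^jz',\ \operatorname{length}(f^j\alpha)\big)\in M\times M\times[0,\infty].
\]
Its first two marginals are $\nu$. For $\vartheta$-almost every $(a,b,t)$ we have $t\le\ell(a)<\infty$, there is a free positive arc of length $t$ from $a$ to $b$, and $b\notin\widehat K$. Concatenation gives
\[
\ell(a)\ge t+\ell(b).
\]
The variables $\ell(a)$ and $\ell(b)$ are finite and have the same distribution. Hence $t=0$ almost everywhere. Along the subsequence defining $\vartheta$, the interior points of $\alpha$ therefore have the same limiting empirical measure as $z$. This gives $\mu=\nu$, a contradiction, and proves the claim.

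The same argument applies to negative arcs. So every point of $\supp\nu\setminus\widehat K$ is the midpoint of a center arc of length $200$ disjoint from $\widehat K$. Such points are dense in $\supp\nu$, which contains a point $y$ of $K$. But an arc of length $200$ with midpoint near $y$ meets $H(y)\subset\widehat K$. This contradiction shows that $\nu(K)=1$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{end}

Let $f$ be non-wandering, and suppose that (3) fails.

\smallskip
\emph{Reduction.} Let $\widetilde M=M$ if $E^c$ is orientable, and otherwise let $\widetilde M$ be the connected double cover orienting $E^c$. Let $\tilde f$ be a lift of $f$ and put $g=\tilde f^2$. Then $g$ preserves an orientation of $E^c$.

Take a minimal non-empty compact $g$-invariant $su$-saturated set. Its images under the group generated by $\tilde f$ and the deck transformations are finite in number, and any two are equal or disjoint. Their union is $\widetilde M$, because (3) fails for $f$. By connectedness the minimal set is $\widetilde M$. So (3) also fails for $g$.

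We check that $g$ is transitive, following Brin \cite{Br}. Points recurrent in both time directions are residual for $f$, and hence for $g$. Let $O$ be a non-empty $g$-invariant open set. Its $s$-saturation is open, and every recurrent point of this saturation lies in $\overline O$. So $\overline O$ is the closure of an $s$-saturated set, and is itself $s$-saturated. Likewise it is $u$-saturated. Thus $\overline O=\widetilde M$. Together with recurrence, this gives residually many points with dense forward and backward orbits.

Given an m.m.e.\ $\mu$ of $f$, choose an ergodic component for $g$ of its deck-invariant lift. This is an m.m.e.\ of $g$ with exponent $2\lambda_c(\mu)$, and different measures $\mu$ give different components. So it suffices to prove that $g$ satisfies (1) or (2). We rename $g$ as $f$. All the preceding results now apply.

\smallskip
\emph{First case: $f$ is not $u$-homogeneous, or not $s$-homogeneous.} By symmetry, assume the former. By Proposition \ref{dicho}, $f$ is $s$-homogeneous and $f^{-1}$ has the stacking property. Corollary \ref{unique}(b), applied to $f^{-1}$, shows that there is at most one m.m.e.\ with $\lambda_c\ge0$.

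Suppose that $\mu$ is an m.m.e.\ with $\lambda_c(\mu)<0$. By Lemma \ref{K}, $K(\mu)$ is compact, invariant, non-empty and different from $M$. By Proposition \ref{chain}(b) it is $su$-saturated. This is excluded, so (1) holds.

\smallskip
\emph{Second case: $f$ is both $u$- and $s$-homogeneous.} Suppose first that some m.m.e.\ $\nu$ has zero exponent. By Lemma \ref{typical} for $f$ and $f^{-1}$, its support is $su$-saturated, so it equals $M$. By Lemma \ref{K}(a) and (c), there is no m.m.e.\ with negative exponent. By symmetry there is none with positive exponent. All m.m.e.'s thus have zero exponent and full support, and Corollary \ref{unique}(a) gives (1).

Suppose now that all m.m.e.'s are hyperbolic. We must show that there is at most one of each sign. Assume that $\mu\ne\mu'$ both have negative exponent. Then $K(\mu)\supset\supp\mu'$ is not empty. Since (3) fails, Proposition \ref{chain} shows that there are also at least two m.m.e.'s with positive exponent.

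Let $X^-$ (resp.\ $X^+$) be the closure of the union of the supports of the m.m.e.'s with negative (resp.\ positive) exponent. By Lemma \ref{typical}, $X^-$ is $u$-saturated and $X^+$ is $s$-saturated. Lemma \ref{K}(c) and Proposition \ref{chain}(a) give
\[
X^-\subset K(\mu)\cup K(\mu')\subset X^+ .
\]
The same argument for $f^{-1}$ gives $X^+\subset X^-$. So $X^-=X^+$ is compact, invariant and $su$-saturated, and it equals $M$. Then $M$ is the union of the two proper closed invariant sets $K(\mu)$ and $K(\mu')$, which contradicts transitivity. The argument for two measures of positive exponent is symmetric. This proves Theorem \ref{main}. \qed

\smallskip
The growth bounds for $g$ are equivalent to those for the original map, and two m.m.e.'s can occur only in the second case. This proves Addendum \ref{add}.

\subsection{Examples for each item of Theorem \ref{main}}\label{examples}

The time-one map of the geodesic flow of a closed hyperbolic surface is accessible and volume preserving. It satisfies (1), with zero center exponent.

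The open sets of \cite{BFT,CP} near time-one maps of transitive Anosov flows consist of maps with minimal strong foliations. These maps are transitive and do not satisfy (3). By \cite[Theorem A]{CP}, open sets of them satisfy (2). So the bound two is attained.

The Kan-type example of \cite{RT} is transitive and has three m.m.e.'s. It has $su$-tori, so item (3) cannot be omitted.

Finally, recurrence cannot be omitted either. Let $A$ be a linear Anosov map of $\mathbb T^2$. Let $\phi$ be a Morse--Smale circle diffeomorphism close to the identity, with $k$ fixed sinks and $k$ fixed sources. The non-wandering set of $A\times\phi$ consists of $2k$ basic sets conjugate to $A$, and this persists under small $C^1$ perturbations. Accessibility is $C^1$-dense \cite{DW}. So there are accessible partially hyperbolic diffeomorphisms of $\mathbb T^3$ with exactly $2k$ m.m.e.'s, for every $k\ge1$.

\end{document}
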